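# Classification and asymptotics of isolated singularities for the fractional Yamabe equation of higher order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the positive singular solutions of $(-\Delta)^su=u^{(n+2s)/(n-2s)}$ on $\mathbb R^n\setminus\{0\}$ for real $1<s<n/2$, provided that $n\le30$, or $s\le4$, or $n-2s\le6$. Up to dilation they form a single one-parameter family of periodic, nondegenerate Fowler solutions. We also prove that local singular solutions converge to a unique Fowler solution and have expansions to arbitrary order. The classification was previously known for $s<1$ and for integer $s$.

## 1. Introduction

Let $0<s<n/2$, $a=\frac{n-2s}2$ and $p=\frac{n+2s}{n-2s}$. The equation $(-\Delta)^su=u^p$ describes conformally flat metrics with constant $Q$-curvature of order $2s$. Following Jin and Xiong [JX], we use its integral form
$$u(x)=c_{n,s}\int_{\mathbb R^n}\frac{u(y)^p}{|x-y|^{2a}}\,dy,\qquad 0<u\in C^\infty(\mathbb R^n\setminus\{0\}),\tag{1.1}$$
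where $c_{n,s}|x|^{-2a}$ is the fundamental solution of $(-\Delta)^s$.

Call $u$ *singular* if it is unbounded near $0$. Singular solutions are radial, by Chen, Li and Ou [CLO]. With $t=-\log|x|$ and $v(t)=|x|^au(x)$, equation (1.1) becomes
$$v=K*v^p,\qquad K(t)=c_{n,s}\int_{S^{n-1}}(2\cosh t-2\theta_1)^{-a}\,d\theta.\tag{1.2}$$
Jin and Xiong constructed periodic solutions of (1.2) for all large periods, and stated the classification of all solutions as an open question.

### Previous results

- For $s=1$, the classification and the convergence of local solutions are in Caffarelli, Gidas and Spruck [CGS]. Korevaar, Mazzeo, Pacard and Schoen [KMPS] found the next term. Han, Li and Li [HLL] obtained expansions to arbitrary order.
- For $s=2$, the classification is due to Frank and König [FK]. König [K] recently proved classification and nondegeneracy for every integer $s$, using the variation-diminishing property of $K$. See [K] also for references on local asymptotics when $s=2$.
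- For $0<s<1$ and $n\ge2$, classification and convergence are due to Jin, Liao and Xiong [JLX1, JLX2], who use the Caffarelli–Silvestre extension. See also Bogo [B] for $s=1/2$, and Andrade, DelaTorre, do Ó, Ratzkin and Wei [A+] for $s$ close to $1$.

To my knowledge, no classification has been proved for any non-integer $s>1$. Work in progress for $s$ slightly above $1$ is announced in [A+].

### New results

Throughout the paper we assume that $1<s<n/2$ and
$$n\le30,\qquad\text{or}\qquad s\le4,\qquad\text{or}\qquad n-2s\le6.\tag{R}$$
Equation (1.2) has the first integral
$$\mathcal H(v)=\frac{v(t)^{p+1}}{p+1}+\iint_{\sigma<t<\tau}K'(\tau-\sigma)\,v(\sigma)^pv(\tau)^p\,d\sigma\,d\tau.\tag{1.3}$$
Its positive constant solution $v_*=(\int K)^{-1/(p-1)}$ has energy $E_*=\mathcal H(v_*)=-\frac snv_*^{p+1}$.

Let $\mathcal K$ be the integral operator on $\mathbb R\times S^{n-1}$ with kernel $c_{n,s}(2\cosh(t-\tau)-2\theta\cdot\theta')^{-a}$. This is the Riesz potential in the coordinates $t$ and $\theta=x/|x|$.

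**Theorem 1.** *Assume* (R).

1. *For each $E\in(E_*,0)$, equation (1.2) has exactly one positive solution with $\mathcal H=E$, up to translation. It is periodic, with least period $T_E$. One translate $v_E$ is even and satisfies $v_E'<0$ on $(0,T_E/2)$. Both $T_E$ and $v_E$ are $C^1$ in $E$.*
2. *Put $v_{E_*}=v_*$. The singular solutions of (1.1) are exactly*
$$|x|^{-a}v_E(\tau-\log|x|),\qquad E\in[E_*,0),\quad \tau\in\mathbb R.$$
3. *Suppose $w=\mathcal K(pv_E^{p-1}w)$ and $|w|\le Ce^{\mu|t|}$ with $\mu<\min(1,a)$. If $E>E_*$, then $w$ is a linear combination of $v_E'$ and $\partial_Ev_E$. If $E=E_*$, it is a linear combination of $\cos\omega t$ and $\sin\omega t$, for a constant $\omega=\omega(n,s)>0$.*

For the local problem, let $u\in C(B_1\setminus\{0\})\cap L^p(B_1)$ be a positive solution of
$$u(x)=c_{n,s}\int_{B_1}\frac{u(y)^p}{|x-y|^{2a}}\,dy+h(x),\qquad 0<h\in C^\infty(B_1).\tag{1.4}$$
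A bar denotes the spherical mean. By [JX, Theorem 1.3],
$$u\le C|x|^{-a}\quad\text{and}\quad u=\bar u\,(1+O(|x|))\quad\text{as }x\to0.\tag{1.5}$$
When $(-\Delta)^sh=0$ in $B_1$, in the sense specified there, the same theorem shows that every nonremovable singularity satisfies
$$\liminf_{x\to0}|x|^au(x)>0.\tag{1.6}$$

**Theorem 2.** *Assume* (R), (1.4) *and* (1.6). *There are a unique $v=v_E(\cdot+\tau)$, with $E\in[E_*,0)$, and a vector $b\in\mathbb R^n$ such that, for every $N$,*
$$|x|^au(x)=v(t)+e^{-t}\big(av(t)-v'(t)\big)\,b\cdot\theta+\sum_jt^{k_j}e^{-\mu_jt}c_j(t,\theta)+O(e^{-Nt})$$
*as $t\to\infty$. The sum is finite, $k_j\in\mathbb N_0$, and $\operatorname{Re}\mu_j>1$. The $c_j$ are bounded and periodic in $t$, with a period in common with $v$.*

Together with the known cases $s\le1$, Theorem 1 answers the question of Jin and Xiong for **every order in dimensions $2\le n\le30$**. It also covers every $s\le4$ in all higher dimensions. Theorem 2 appears to be new for integers $s\ge3$ as well.

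I do not settle the classification for non-integer $4<s<n/2-3$ when $n\ge31$. Section 7 explains why the method needs some restriction.

### Method

The plan for Theorem 2 comes from [HLL]. One regards the difference of two solutions as a solution of a linear equation on the cylinder, and moves an exponential weight through the gaps between indicial roots. A first integral controls the borderline part of the spherical mean.

In [HLL] the radial solutions are already classified. Here we study a similar linear equation for the difference of two arbitrary solutions in order to obtain the classification. The main new step is that a gap just beyond the first indicial root $a$ stays open for every potential arising from such a difference.

We prove this with a multiplier of Popov type [P, FZ], which reduces it to an inequality for arguments of Gamma functions. The choice of multiplier was suggested by the monotonicity formula of [FLS]. Frequency conditions that give planar dynamics go back to R. A. Smith [S]. The passage from a two-dimensional linear theory to the classification follows the Hamiltonian scheme of [JLX1], carried out here without an extension problem.

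## 2. The kernel and a priori bounds

Write $\hat f(z)=\int e^{-zt}f(t)\,dt$. On spherical harmonics of degree $\ell$, the operator $\mathcal K$ is convolution with an even kernel $K_\ell$, where $K_0=K$. By [DG, Theorem 1.1],
$$\hat K_\ell(z)=4^{-s}\,\frac{\Gamma(\frac{a+\ell+z}2)\,\Gamma(\frac{a+\ell-z}2)}{\Gamma(\frac{a+\ell+z}2+s)\,\Gamma(\frac{a+\ell-z}2+s)},\qquad|\operatorname{Re}z|<a+\ell.\tag{2.1}$$
We also write $\hat K$ for the meromorphic continuation of $\hat K_0$. Let $G_b(t)=e^{-b|t|}/(2b)$.

**Lemma 3.**

1. *$0<K_\ell\le C_\ell e^{-(a+\ell)|t|}$, and $K_\ell<K_1$ for $\ell\ge2$.*
2. *$K=G_a*J$, where $J>0$ is even and $e^{\nu|t|}J\in L^1$ for every $\nu<a+2$.*
3. *Put $\kappa=\hat J(a)>0$ and $R=K-\kappa G_a$. Then $|R|+|R'|\le C_\nu e^{-\nu|t|}$ for every $\nu<a+2$.*
4. *If $f$ is continuous, odd, $T$-periodic and nonnegative on $(0,T/2)$, then so is $J*f$.*

*Proof.* For $b,\sigma>0$ put
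$$k_{b,\sigma}(t)=\frac{2^{1-\sigma}}{\Gamma(\sigma)}e^{-bt}(1-e^{-2t})^{\sigma-1}1_{t>0},\qquad G_{b,\sigma}=k_{b,\sigma}*k_{b,\sigma}(-\,\cdot).$$
The Beta integral gives $\hat k_{b,\sigma}(z)=2^{-\sigma}\Gamma(\frac{b+z}2)/\Gamma(\frac{b+z}2+\sigma)$. Hence
$$K_\ell=G_{a+\ell,s},\qquad G_{b,1}=G_b,\qquad G_{b,\sigma+1}=G_b*G_{b+2,\sigma}.$$
This proves (1), and it proves (2) with $J=G_{a+2,s-1}$. Part (3) follows from
$$R(t)=-\frac1a\int_t^\infty\sinh(a(\tau-t))J(\tau)\,d\tau,\qquad t>0.$$

Each $G_b$ has property (4), by the maximum principle on $(0,T/2)$. For $0<\sigma\le1$, the binomial series of $(1-e^{-2t})^{\sigma-1}$ has nonnegative coefficients. So $G_{b,\sigma}$ is a nonnegative combination of the $G_{b+2j}$ and has property (4) too. Finally, $J$ is a convolution of such kernels. ∎

Let $\mathcal A$ be the set of continuous nonnegative solutions of (1.2). Since $K(t+\tau)\le e^{a|\tau|}K(t)$, each $v\in\mathcal A$ satisfies
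$$v(t+\tau)\le e^{a|\tau|}v(t).\tag{2.2}$$
Therefore $v(t)\ge v(t)^p\int K(\tau)e^{-pa|\tau|}d\tau$, and so $v<\Lambda$ for a constant $\Lambda=\Lambda(n,s)$. By Lemma 3(2), $v$ solves
$$\mathcal N(v):=-v''+a^2v-J*v^p=0.$$
If $v\not\equiv0$, then $v$ is positive and smooth, and $|v'|<av$. By Arzelà–Ascoli and dominated convergence, $\mathcal A$ is compact in $C^2_{\rm loc}$.

We work in the larger class
$$\mathcal B=\{V\in C^2(\mathbb R):\ 0<V\le\Lambda,\ |V'|\le aV,\ V''\in L^\infty\},$$
with the $C^1_{\rm loc}$ topology. Put
$$\mathcal L_qw=-w''+a^2w-J*(qw).$$
For $V_1,V_2\in\mathcal B$ we have
$$\mathcal N(V_1)-\mathcal N(V_2)=\mathcal L_q(V_1-V_2),\qquad q=p\int_0^1(\sigma V_1+(1-\sigma)V_2)^{p-1}d\sigma.\tag{2.3}$$
Because $(p-1)a=2s$, this potential belongs to
$$\mathcal Q=\{q\in C^1(\mathbb R):\ 0\le q\le p\Lambda^{p-1},\ |q'|\le2sq\}.$$

## 3. A gap for all potentials in $\mathcal Q$

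The next lemma is the only place where (R) is used directly.

**Lemma 4.** *There are $\gamma$ with $\max(a,1)<\gamma\le a+1$, and a function*
$$M(\xi)=i\xi+c_1+\frac{c_2}{i\xi+c_0},\qquad c_0,c_1>s,\quad c_2\ge0,$$
*such that $\operatorname{Re}\big[M(\xi)\hat K(\gamma+i\xi)\big]\le0$ for all real $\xi$.*

*Proof.* By conjugation and continuity it suffices to take $\xi=2\eta>0$. For $x>0$ put
$$\alpha(x)=\arctan(\eta/x),\qquad\vartheta(x)=\operatorname{Im}\log\Gamma(x+i\eta).$$
Then
$$\vartheta(x+1)-\vartheta(x)=\alpha(x),\qquad \vartheta'(x)=\sum_{j\ge0}\frac{\eta}{(x+j)^2+\eta^2}.$$
Thus $\vartheta$ is increasing and concave, and
$$\vartheta'(x)\le\min(3,5\eta)\qquad\text{for }x\ge\tfrac12.\tag{3.1}$$
For $b>0$ and $x,y\ge0$ define
$$D_b(x,y)=\vartheta(b+x)+\vartheta(b+y)-\vartheta(b)-\vartheta(b+x+y).$$
This is symmetric and nondecreasing in $x$ and $y$, and
$$0\le D_b(x,y)\le\vartheta(b+\min(x,y))-\vartheta(b).\tag{3.2}$$

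Write $\gamma=a+2\delta$, with $0<\delta\le\frac12$ and $\gamma>1$. By (2.1),
$$-\frac1{\hat K(\gamma+2i\eta)}=4^s(\delta+i\eta)\frac{\Gamma(a+s+\delta+i\eta)\,\Gamma(s-\delta-i\eta)}{\Gamma(a+\delta+i\eta)\,\Gamma(1-\delta-i\eta)}.$$
With $x_1=a+s+\delta-1$, the argument of this number is
$$\Phi=\alpha(\delta)+\alpha(x_1)-D_{1-\delta}(s-1,\gamma-1).$$
We must arrange $|\Phi-\arg M|\le\pi/2$.

*Case 1: $s\le3$ or $a\le2$.* Take $\delta=\frac12$ and $M=i\xi+2x_1$. Here $2x_1=2a+2s-1>s$, and
$$\Phi-\arg M=\alpha(\tfrac12)-D_{1/2}(s-1,a).$$
By (3.2), $0\le D_{1/2}(s-1,a)\le\alpha(\frac12)+\alpha(\frac32)$. The required bound follows.

*Case 2: $s>3$ and $a>2$.* We first show that
$$D_*:=\sup_{\eta>0}D_1(s-2,a-1)<\pi.\tag{3.3}$$
For $0<x<x'$, the difference $\alpha(x)-\alpha(x')$ is largest at $\eta=\sqrt{xx'}$, where it equals $\arcsin\frac{x'-x}{x'+x}$.

If $s\le4$ or $a\le3$, then (3.3) follows from symmetry, monotonicity and
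$$D_1(2,y)=\alpha(1)-\alpha(1+y)+\alpha(2)-\alpha(2+y)\le\arcsin\frac y{y+2}+\arcsin\frac y{y+4}<\pi.$$
If $n\le30$, then $(s-2)+(a-1)\le12$. Concavity of $\vartheta$ and monotonicity of $D_1$ give
$$D_1(s-2,a-1)\le D_1(6,6)=\sum_{j=1}^6\big(\alpha(j)-\alpha(13-j)\big)\le\sum_{j=1}^6\arcsin\frac{13-2j}{13}.$$
The last sum is less than $1.01+0.77+0.57+0.40+0.24+0.08=3.07$. This proves (3.3).

Now put $x_0=s-1-\delta$ and take
$$M=\frac{(i\xi+2x_1)(i\xi+2x_1-2)}{i\xi+2x_0}=i\xi+2(x_1+\gamma-1)+\frac{4\gamma(\gamma-1)}{i\xi+2x_0}.$$
This has the required form, since $2x_1>2x_0\ge2s-3>s$. The recurrence for $\vartheta$ gives
$$\Phi-\arg M=\alpha(\delta)-D,\qquad D=D_{1-\delta}(s-2,\gamma-1)\ge0.$$
It remains to ensure that $D\le\pi/2+\alpha(\delta)$.

For $\eta\le\eta_0:=\pi/(10s)$, (3.1) and (3.2) give $D\le5s\eta\le\pi/2$. For $\eta\ge\eta_0$, (3.1) gives $D\le D_*+12\delta$, while $\alpha(\delta)\ge\arctan(\eta_0/\delta)$. By (3.3), any sufficiently small $\delta$ works. ∎

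Fix this $\gamma$, and fix $\lambda\in(\gamma,a+2)$. Define
$$H^k_\pm=e^{\pm\gamma t}H^k(\mathbb R),\qquad X^k_\nu=\cosh(\nu t)H^k(\mathbb R)\quad(\nu=\gamma,\lambda).$$
We write $\|\cdot\|$ for the norm of $X^1_\lambda$. By Young's inequality, convolution with $J$ is bounded on all these spaces.

**Proposition 5.** *The following hold for $q\in\mathcal Q$, with constants independent of $q$.*

1. *$\mathcal L_q:H^2_\pm\to H^0_\pm$ is invertible, with inverse of norm at most $C$.*
2. *$\|w\|_{X^2_\gamma}\le C\big(\|\mathcal L_qw\|_{X^0_\gamma}+\|w\|\big)$ for all $w\in X^2_\gamma$.*
3. *The space $Z_q=\{w\in X^2_\gamma:\mathcal L_qw=0\}$ has dimension two.*

*Proof.* (1) Let $w\in H^2_+$ and $g=\mathcal L_qw$. Put $W=e^{-\gamma t}w$, $F=qW$ and $Y=(\partial_t+c_0)^{-1}W$. Integrating by parts and using $q'\le2sq$, we get
$$\begin{aligned}\int F\,(W'+c_1W+c_2Y)&=\int\Big(c_1q-\frac{q'}2\Big)W^2+c_2\int\Big(c_0q-\frac{q'}2\Big)Y^2\\&\ge(c_1-s)\int qW^2\ \ge\ c\|F\|_2^2.\end{aligned}$$
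On the line $z=\gamma+i\xi$, the equation reads
$$\hat W(i\xi)=\frac{\hat J(z)\hat F(i\xi)+\hat g(z)}{a^2-z^2}=\hat K(z)\hat F(i\xi)+\frac{\hat g(z)}{a^2-z^2}.\tag{3.4}$$
The function $M(\xi)/(a^2-z^2)$ is bounded. So Plancherel's theorem and Lemma 4 give
$$\int F\,(W'+c_1W+c_2Y)\le C\|F\|_2\|g\|_{H^0_+}.$$
Thus $\|F\|_2\le C\|g\|_{H^0_+}$, and (3.4) yields $\|w\|_{H^2_+}\le C\|g\|_{H^0_+}$.

The operator $\mathcal L_0$ is invertible, and $\sigma q\in\mathcal Q$ for $0\le\sigma\le1$. The method of continuity proves (1) for the plus sign. Reflection in $t$ gives the minus sign.

(2) Take a smooth $\chi$ with $\chi=0$ for $t\le-1$ and $\chi=1$ for $t\ge1$. Then $\mathcal L_q(\chi w)=\chi\mathcal L_qw+r$, where
$$r(t)=-2\chi'w'-\chi''w+\int J(t-\tau)\big(\chi(t)-\chi(\tau)\big)(qw)(\tau)\,d\tau.$$
Wherever the integrand is nonzero, $|t|+|\tau|\le|t-\tau|+2$. Young's inequality therefore gives $\|e^{\lambda|t|}r\|_2\le C\|w\|$. Apply (1) to $\chi w\in H^2_+$ and to $(1-\chi)w\in H^2_-$, and add.

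(3) Since $X^0_\gamma=H^0_++H^0_-$, part (1) shows that $\mathcal L_{\sigma q}:X^2_\gamma\to X^0_\gamma$ is onto for $0\le\sigma\le1$. The index is constant along a norm-continuous path of semi-Fredholm operators. Hence the dimension of the kernel does not depend on $\sigma$. At $\sigma=0$ the kernel is spanned by $e^{\pm at}$. ∎

For $v\in\mathcal A\setminus\{0\}$, write $Z(v)=Z_q$ with $q=pv^{p-1}$.

In the notation of Lemma 4, for $\xi>0$ we have
$$\frac d{d\xi}\log\hat K(i\xi)=\vartheta'(\tfrac a2+s)-\vartheta'(\tfrac a2)<0.\tag{3.5}$$
Also $\hat K(i\xi)\to0$ as $\xi\to\infty$. So there is a unique $\omega>0$ with $p\hat K(i\omega)=\hat K(0)$. By Proposition 5(3),
$$Z(v_*)=\operatorname{span}(\cos\omega t,\sin\omega t).\tag{3.6}$$

## 4. The Hamiltonian and a stability estimate

Formula (1.3) cannot be linearized in directions that grow like $e^{\gamma|t|}$, because $K$ decays too slowly. We therefore rewrite it using the faster kernel $R$.

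Let $V>0$ be $C^2$, with $V,V',V''$ bounded. Put $f=V^p$ and $y=(V-R*f)/\kappa$, and define
$$H_t(V)=\frac{V(t)^{p+1}}{p+1}+\frac\kappa2\big(y'(t)^2-a^2y(t)^2\big)+\iint_{\sigma<t<\tau}R'(\tau-\sigma)f(\sigma)f(\tau)\,d\sigma\,d\tau.\tag{4.1}$$
The double integral has derivative $-f\,(R*f)'$. Moreover, $\kappa(-y''+a^2y-f)=\mathcal N(V)$. Hence
$$\frac d{dt}H_t(V)=\kappa y'(f+y''-a^2y)=-y'\,\mathcal N(V).\tag{4.2}$$

For $v\in\mathcal A$ we have $y=G_a*f$, and so
$$\tfrac12(y'^2-a^2y^2)=\iint_{\sigma<t<\tau}G_a'(\tau-\sigma)f(\sigma)f(\tau)\,d\sigma\,d\tau.$$
Thus $H_t(v)$ is independent of $t$ and equals (1.3). The function $\mathcal H$ is continuous on $\mathcal A$ and invariant under translation and reflection.

Fix $v\in\mathcal A\setminus\{0\}$ and put $q=pv^{p-1}$. Let $\dot H_t(w)$ be the linearization of (4.1) at $v$. For $\lambda<\nu<a+2$, Lemma 3(3) gives
$$|\dot H_t(w)|\le C\Big(|w(t)|+|w'(t)|+\int e^{-\nu|t-\tau|}|w(\tau)|\,d\tau\Big).\tag{4.3}$$
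Linearizing (4.2) gives
$$\frac d{dt}\dot H_t(w)=-y'\,\mathcal L_qw.\tag{4.4}$$
This holds first for $w\in C_c^\infty$, and then for $w\in X^2_\gamma$ by density.

**Lemma 6.** *If $v\in\mathcal A$ is nonconstant, then $\{w\in Z(v):\dot H_0(w)=0\}=\mathbb Rv'$.*

*Proof.* By translation invariance, $v'\in Z(v)$ and $\dot H_0(v')=0$. Since $\dim Z(v)=2$, it suffices to show that $\dot H_0$ does not vanish identically on $Z(v)$.

As $-y''+a^2y=v^p$, the function $y$ is nonconstant. Choose $g\in C_c^\infty$ with $\int y'g=1$, and solve $\mathcal L_qw_\pm=g$ with $w_\pm\in H^2_\pm$. By (4.3), $\dot H_t(w_\pm)\to0$ as $t\to\mp\infty$. Then (4.4) gives
$$\dot H_0(w_+)=-\int_{-\infty}^0y'g,\qquad\dot H_0(w_-)=\int_0^\infty y'g.$$
So $w_--w_+\in Z(v)$ and $\dot H_0(w_--w_+)=1$. ∎

We now attach two coordinates to each $v\in\mathcal A\setminus\{0\}$.

- If $v$ is nonconstant, fix $t_0$ with $v'(t_0)\ne0$ and put $\Pi V=(V(t_0),H_0(V))$.
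- If $v=v_*$, put $\Pi V=(V(0),V'(0))$.

**Lemma 7.** *There are a neighbourhood $\mathcal U$ of $v$ in $\mathcal B$ and a constant $C$ such that, for $V_1,V_2\in\mathcal U$,*
$$\|V_1-V_2\|\le C\Big(|\Pi V_1-\Pi V_2|+\|\mathcal N(V_1)-\mathcal N(V_2)\|_{X^0_\gamma}\Big).$$
*In particular, $\Pi$ is injective on $\mathcal U\cap\mathcal A$.*

*Proof.* Otherwise there are $V_1^k,V_2^k\to v$ for which the expression in parentheses is $o(d_k)$, where $d_k=\|V_1^k-V_2^k\|>0$. Put $w_k=(V_1^k-V_2^k)/d_k$.

By (2.3), $\mathcal L_{q_k}w_k\to0$ in $X^0_\gamma$, where $q_k\in\mathcal Q$ and $q_k\to q$ locally uniformly. By Proposition 5(2), $w_k$ is bounded in $X^2_\gamma$. Since $\lambda>\gamma$, a subsequence converges in $X^1_\lambda$ and in $C^1_{\rm loc}$. Its limit $w$ lies in $Z(v)$ and has $\|w\|=1$.

If $v=v_*$, then $w(0)=w'(0)=0$. This contradicts (3.6).

If $v$ is nonconstant, then $w(t_0)=0$. Apart from its first term, (4.1) is quadratic in $(V,f)$. The difference quotients of $f$ are $q_kw_k$, and these converge to $qw$ in $X^0_\lambda$. Hence Lemma 3(3) and dominated convergence give
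$$\dot H_0(w)=\lim_k\frac{H_0(V_1^k)-H_0(V_2^k)}{d_k}=0.$$
By Lemma 6, $w$ is a multiple of $v'$. Since $v'(t_0)\neq0$, we get $w=0$, a contradiction. ∎

## 5. Proof of Theorem 1

Put $K^T(x)=TK(Tx)$. For a positive $1$-periodic function $\phi$, the function $\phi(t/T)$ solves (1.2) exactly when
$$\mathcal F(\phi,T):=\phi-K^T*\phi^p=0.$$
The map $T\mapsto K^T$ is $C^1$ into $L^1$. So on the positive functions in $C^2(\mathbb R/\mathbb Z)$, the derivatives $\mathcal F_\phi,\mathcal F_T,\mathcal F_{\phi T}$ are continuous. Also, $\mathcal F_\phi$ is the identity minus a compact operator.

Let $\mathcal P\subset\mathcal A$ be the set of nonconstant periodic solutions. An *orbit* is the set of translates of a solution.

**Step 1: solutions near $v_*$.** On even functions, $\mathcal F_\phi(v_*,T)$ multiplies $\cos2\pi jx$ by $1-p\hat K(2\pi ij/T)/\hat K(0)$. By (3.5), at $T=2\pi/\omega$ only the eigenvalue with $j=1$ vanishes, and it crosses zero with nonzero speed.

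The Crandall–Rabinowitz theorem on bifurcation from a simple eigenvalue [CR, Theorem 1.7] gives a continuous family of even $T^\epsilon$-periodic solutions
$$v^\epsilon(t)=v_*+\epsilon\cos(2\pi t/T^\epsilon)+o(\epsilon),\qquad T^\epsilon\to2\pi/\omega.$$
The error is measured in $C^2$.

For small $\epsilon>0$, the loop $(v^\epsilon,\partial_tv^\epsilon)$ winds once around $(v_*,0)$. It shrinks to that point as $\epsilon\to0$. So for every small $\epsilon_0>0$, the loops with $0\le\epsilon\le\epsilon_0$ cover a neighbourhood of $(v_*,0)$.

By Lemma 7, the translates of these $v^\epsilon$ form a neighbourhood of $v_*$ in $\mathcal A$. In particular, the translates of a nonconstant solution cannot accumulate at $v_*$.

**Step 2: every nonconstant $v\in\mathcal A$ with $\inf v>0$ is periodic.** Choose $t_k\to\infty$ with $v(\cdot+t_k)\to\tilde v\in\mathcal A$. The limit is neither $0$ nor $v_*$, so it is nonconstant. It has the same energy as $v$.

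Take $t_0$ with $\tilde v'(t_0)\ne0$. After changing $t_k$ by $o(1)$, we have $v(t_0+t_k)=\tilde v(t_0)$. Lemma 7 gives $v(\cdot+t_k)=\tilde v$ for all large $k$. Hence $v$ is periodic.

**Step 3: continuation in the energy.** Let $v=\phi_0(\cdot/T_0)\in\mathcal P$, and consider
$$(\phi,T,\epsilon)\longmapsto\Big(\mathcal F(\phi,T)+\epsilon\phi_0',\ \int_0^1\phi\,\phi_0',\ H_0(\phi(\cdot/T))\Big).\tag{5.1}$$
This is a $C^1$ map near $(\phi_0,T_0,0)$ in $C^2(\mathbb R/\mathbb Z)\times\mathbb R^2$. Its derivative is Fredholm of index zero. Since $K$ is even,
$$\int_0^1\mathcal F(\phi,T)\,(\phi^p)'=0\qquad\text{for all }\phi,T.\tag{5.2}$$

Let $(\dot\phi,\dot T,\dot\epsilon)$ be in the kernel of the derivative at $(\phi_0,T_0,0)$. Differentiating (5.2) gives $\dot\epsilon\int_0^1\phi_0'(\phi_0^p)'=0$, so $\dot\epsilon=0$. Therefore
$$w(t)=\dot\phi(t/T_0)-(\dot T/T_0)\,t\,v'(t)$$
belongs to $Z(v)$ and satisfies $\dot H_0(w)=0$. By Lemma 6, $w\in\mathbb Rv'$. Boundedness forces $\dot T=0$, and the second component of (5.1) forces $\dot\phi=0$.

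The inverse function theorem now gives a locally unique $C^1$ family of preimages of $(0,0,E)$, for $E$ near $\mathcal H(v)$. By (5.2), these have $\epsilon=0$. They are thus periodic solutions of energy $E$.

Their translates form a neighbourhood of the orbit of $v$ in $\mathcal A$. Indeed, given a solution near $v$, translate the member of the family with the same energy so that the values at $t_0$ agree. Then apply Lemma 7.

**Step 4: one orbit at each energy.** If $\inf v=0$, then (2.2) shows that some translates of $v$ converge to $0$. Hence $\mathcal H(v)=0$. By Step 2, every other element of $\mathcal A$ lies in $\mathcal P\cup\{v_*\}$.

By Step 3, $\mathcal H$ has no local extremum at a point of $\mathcal P$. Since $\mathcal A$ is compact, the maximum of $\mathcal H$ is $0$, and its minimum is attained only at $v_*$. Consequently
$$\mathcal P=\{v\in\mathcal A:E_*<\mathcal H(v)<0\}.$$

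By Step 3 and compactness, each level $E\in(E_*,0)$ consists of finitely many orbits. Their continuations exhaust the nearby levels. So $\mathcal H$ makes the space of orbits in $\mathcal P$ a finite covering of the interval $(E_*,0)$. Each component of this covering maps bijectively onto the interval.

As $E\downarrow E_*$, solutions of energy $E$ converge to $v_*$, by compactness. By Step 1, every component therefore meets the connected family $\{v^\epsilon:0<\epsilon\le\epsilon_0\}$. Hence there is exactly one component, and exactly one orbit at each energy.

**Step 5: shape.** By uniqueness, the reflection of $v\in\mathcal P$ is a translate of $v$. So each orbit contains an even solution. The family of Step 3 through an even solution is even, by local uniqueness.

Let $S$ be the set of energies whose orbit contains an even $v$, of least period $T$, with
$$v'<0\ \text{ on }(0,T/2),\qquad v''(0)<0<v''(T/2).$$
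The set $S$ is nonempty by Step 1 and open by Step 3.

Suppose $E_k\in S$ and $E_k\to E\in(E_*,0)$. Apply Step 3 to an even solution $v$ of energy $E$, with its least period $T$. We obtain even $1$-periodic functions $\phi_k\to\phi_0$, corresponding to the energies $E_k$.

For large $k$, the least period of $\phi_k$ is $1$. Otherwise $\phi_0$ would be constant or have a smaller period. Since $E_k\in S$, the only critical points of $\phi_k$ modulo $1$ are then $0$ and $1/2$. Thus $v$ is monotone on $(0,T/2)$.

After a shift by $T/2$ if necessary, $\psi=-v'$ is nonnegative there. By Lemma 3(4),
$$-\psi''+a^2\psi=J*(pv^{p-1}\psi)\ge0\qquad\text{on }(0,T/2).$$
The strong maximum principle and Hopf's lemma give $E\in S$. Hence $S=(E_*,0)$. This proves part (1).

**Step 6: zero energy gives no singularity.** Let $v\in\mathcal A\setminus\{0\}$ have $\mathcal H(v)=0$. Then $\liminf_{t\to\infty}v=0$. Otherwise a limit of translates would have positive infimum and zero energy, contrary to Step 4.

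Choose $\rho\in(1,p]$ with $a\rho<\lambda$. By (2.2),
$$v(\tau)^p\le Cv(t)^\rho e^{a\rho|t-\tau|}.$$
Inserting this in (4.1) gives
$$0=\frac{v'^2-a^2v^2}{2\kappa}+O(v^{1+\rho}),\qquad\text{so}\qquad\frac{|v'|}v=a+O(v^{\rho-1}).\tag{5.3}$$
There is a point where $v$ is as small as we like and $v'<0$. By (5.3), $v$ decreases exponentially from that point on. The error in (5.3) is then integrable, so $v\le Ce^{-at}$ for $t\geq0$.

Thus $u$ is bounded near the origin. Since singular solutions are radial, part (2) follows.

**Step 7: nondegeneracy.** Let $v$ be a translate of $v_E$, and let $q=pv^{p-1}$. Formula (2.1) gives
$$(a+z)\hat K(z)=(pa+z)\hat K_1(z+1).$$
Apply this identity and its reflection to (1.2). We find that the positive functions $\varphi_\pm=e^{\pm t}(av\pm v')$ satisfy
$$\varphi_\pm=K_1*(q\varphi_\pm).$$
We use them as barriers, as König [K] does for integer orders.

*Comparison principle.* Let $\varphi$ be $\varphi_-$ or $\varphi_++\varphi_-$. Let $\ell\ge1$, and let $w=K_\ell*(qw)$ be complex-valued. If $|w|/\varphi$ attains a positive maximum $m$, then $\ell=1$ and $w$ is a constant multiple of $\varphi$.

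Indeed, at the maximum point,
$$m\varphi=|w|\le K_\ell*(q|w|)\le m\,K_1*(q\varphi)=m\varphi.$$
Equality holds throughout, and Lemma 3(1) gives the assertion.

Now let $w$ be as in part (3). Its coefficients of degree $\ell\ge1$ are $o(\varphi_++\varphi_-)$ at both ends, so they vanish. Its spherical mean belongs to $Z(v_E)$.

For $E=E_*$, use (3.6). For $E>E_*$, the function $\partial_Ev_E$ lies in $Z(v_E)$ and has $\dot H_0(\partial_Ev_E)=1$. So it spans $Z(v_E)$ together with $v_E'$. This proves part (3). ∎

## 6. Proof of Theorem 2

Absorb the integral over $B_1\setminus B_{1/2}$ into $h$, and rescale. We may then assume that $h$ is bounded, and that $V=|x|^au$ lies between two positive constants for $t\ge0$. By (1.4) and (1.5),
$$V=\mathcal K(1_{t\ge0}V^p)+e^{-at}h(e^{-t}\theta),\qquad V=\bar V+O(e^{-t})\qquad(t\ge0).\tag{6.1}$$

**Step 1: the first integral of the mean.** Since $V-\bar V$ has mean zero, $\overline{V^p}=\bar V^p+O(e^{-2t})$. Averaging (6.1) shows that $\bar V$ is bounded in $C^2([1,\infty))$. It also shows that every limit of translates of $\bar V$ at $+\infty$ is an element of $\mathcal A$ with positive infimum.

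These limits satisfy the strict inequalities $v<\Lambda$ and $|v'|<av$. Hence so does $\bar V$ for large $t$. By cutting off $(\log\bar V)'$ over a short interval, we obtain $U\in\mathcal B$ with $U=\bar V$ for large $t$.

The mean $\bar h(r)$ is smooth and even near $r=0$. Therefore
$$(-\partial_t^2+a^2)\big(e^{-at}\bar h(e^{-t})\big)=O(e^{-(a+2)t})\qquad\text{as }t\to\infty.$$
Since $e^{2|t|}J\in L^1$, we conclude that $|\mathcal N(U)|\le C\min(1,e^{-2t})$ on $\mathbb R$.

Fix $1<\beta<\min(2,\gamma)$, and put $U_j=U(\cdot+j)$ for $j\in\mathbb N$. By (4.2), there is a constant $E$ such that
$$|H_0(U_j)-E|+\|\mathcal N(U_j)\|_{X^0_\gamma}\le Ce^{-\beta j}.\tag{6.2}$$
All limits of the $U_j$ have energy $E$. Hence $E\in[E_*,0)$, and they are all translates of $v_E$.

**Step 2: convergence to one solution.** We claim that some translate $v$ of $v_E$ satisfies
$$\bar V=v+O(e^{-\beta t}).\tag{6.3}$$

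Suppose first that $E>E_*$. Along any convergent subsequence of the $U_j$, compare $U_j$ with the nearby translate of $v_E$ that has the same value at $t_0$. Lemma 7 and (6.2) bound the distance by $Ce^{-\beta j}$. By compactness, there are therefore $\sigma_j\in\mathbb R/T_E\mathbb Z$ with
$$\|U_j-v_E(\cdot+j+\sigma_j)\|\le Ce^{-\beta j}\qquad\text{for all }j.$$
Translation by $\pm1$ is bounded on $X^1_\lambda$, and the orbit of $v_E$ is an embedded $C^1$ circle in that space. Hence $\operatorname{dist}(\sigma_j,\sigma_{j+1})\le Ce^{-\beta j}$. Summing over $j$ gives (6.3).

Suppose next that $E=E_*$. By Step 1 of Section 5, for large $j$ there are $v_j\in\mathcal A$ with $\Pi v_j=\Pi U_j$. They have bounded periods, and $r_j=\sup|v_j-v_*|$ tends to zero. Lemma 7 gives $\|U_j-v_j\|\le Ce^{-\beta j}$.

Comparing $v_j$ with $v_{j+1}(\cdot-1)$ on a fixed interval longer than all the periods gives $|r_{j+1}-r_j|\le Ce^{-\beta j}$. Thus $r_j\le Ce^{-\beta j}$, and (6.3) holds with $v=v_*$.

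The function $v$ is unique, since two continuous periodic functions whose difference tends to zero coincide.

**Step 3: expansion to arbitrary order.** Let $T$ be a period of $v$. Put
$$q=pv^{p-1},\qquad W=1_{t\ge0}(V-v),\qquad Q=1_{t\ge0}(V^p-v^p-qW).$$
Then $W=O(e^{-t})$ and $Q=O(e^{-2t})$. On the whole cylinder,
$$W-\mathcal K(qW)=\mathcal KQ+g,\tag{6.4}$$
where $g$ is bounded and
$$g=e^{-at}h(e^{-t}\theta)-\mathcal K(1_{t<0}v^p)\qquad\text{for }t\ge0.$$

Call $t^ke^{-\mu t}c(t,\theta)$ a *term* if $k\in\mathbb N_0$, $\operatorname{Re}\mu>0$, and $c$ is bounded, Borel and $T$-periodic in $t$. Let $F$ be bounded and exponentially small as $t\to+\infty$. Say that $F$ *expands to order $N$* if, for each $N'<N$, it is a finite sum of terms plus $O(e^{-N't})$ as $t\to+\infty$.

The function $g$ expands to every order. This follows from Taylor's formula for $h$ and from the Gegenbauer series
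$$(2\cosh t-2\theta\cdot\theta')^{-a}=\sum_{k\ge0}C_k^{(a)}(\theta\cdot\theta')\,e^{-(a+k)t},\qquad t>0.\tag{6.5}$$

Let $\mathcal Y$ be the space of bounded Borel functions on $[0,T)\times S^{n-1}$, with the supremum norm. For $|\zeta|$ slightly larger than $1$, define
$$F^\#(\zeta)=\sum_{m\in\mathbb Z}\zeta^mF(\cdot+mT)\in\mathcal Y.$$
A term, cut off at $t=0$, has a rational transform whose only pole is $e^{\mu T}$. Every principal part at that point comes from a finite sum of terms. By Cauchy's estimates for Laurent coefficients, $F$ therefore expands to order $N$ if and only if $F^\#$ continues meromorphically to $1<|\zeta|<e^{NT}$.

We have $(\mathcal KF)^\#=\mathcal K^\#F^\#$, where $\mathcal K^\#(\zeta)=\sum_m\zeta^m\mathcal K_m$. Here $\mathcal K_m$ is the operator on $\mathcal Y$ obtained by replacing $t-\tau$ with $t-\tau+mT$ in the kernel of $\mathcal K$. It is compact, since its kernel is at most weakly singular.

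By (6.5), there are finite-rank operators $A_k$ such that, for every integer $N$,
$$\mathcal K_m=\sum_{k<N}e^{-(a+k)mT}A_k+O(e^{-(a+N)mT})\qquad\text{as }m\to+\infty.$$
So $\mathcal K^\#$ is meromorphic in $|\zeta|>e^{-aT}$, with compact values and principal parts of finite rank.

The meromorphic Fredholm theorem [RV] says that, for such a family, $(I-\mathcal K^\#q)^{-1}$ is meromorphic provided it exists at one point. If $|\zeta|=1$, a null vector of $I-\mathcal K^\#(\zeta)q$ extends to a bounded solution of
$$w=\mathcal K(qw),\qquad w(t+T,\theta)=\zeta^{-1}w(t,\theta).$$
By Theorem 1(3), a nonzero solution exists for at most two such $\zeta$. So the Fredholm theorem applies, and (6.4) becomes
$$W^\#=(I-\mathcal K^\#q)^{-1}(\mathcal K^\#Q^\#+g^\#).\tag{6.6}$$

We now iterate as in [HLL]. Since $W=O(e^{-t})$, it expands to order $1$, and $W^\#$ has no poles in $|\zeta|<e^T$. Suppose $W$ expands to order $N\ge1$. Its exponents have real part at least $1$, and $Q$ vanishes to second order in $W$. Taylor's formula shows that $Q$ expands to order $N+1$. By (6.6), so does $W$. Hence $W$ expands to every order.

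**Step 4: the first correction.** The bound $W=O(e^{-t})$ gives $\|W^\#(\zeta)\|_{\mathcal Y}\le C/(e^T-|\zeta|)$. So all poles on $|\zeta|=e^T$ are simple. By (6.3), their residues have spherical mean zero.

Project (6.4) onto a spherical harmonic of degree $\ell\ge1$. Both $K_\ell$ and the projection of $g$ are $O(e^{-(a+1)t})$ as $t\to+\infty$, and $Q=O(e^{-2t})$. Their transforms are therefore holomorphic near $|\zeta|=e^T$.

Take the residue at a pole $\zeta$ on this circle. The corresponding term $w$ in the projected expansion satisfies
$$w=K_\ell*(qw),\qquad w(t+T)=\zeta^{-1}w(t).$$
Thus $|w|/\varphi_-$ is continuous and periodic. By the comparison principle of Section 5, either $w=0$, or $\ell=1$ and $w$ is a multiple of $\varphi_-$.

The terms with $\operatorname{Re}\mu=1$ consequently sum to $e^{-t}(av-v')\,b\cdot\theta$. The vector $b$ is real because $W$ is real. ∎

## 7. The remaining cases

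Both theorems hold whenever $1<s<n/2$ and the conclusion of Lemma 4 holds. In particular, they hold whenever (3.3) does. No optimality is claimed for the number $30$.

Proposition 5, however, cannot hold for all $(n,s)$. Fix $s>6$ and let $n\to\infty$. Then $p\to1$, and Stirling's formula gives
$$\hat K(0)/\hat K(a\zeta)\to(1-\zeta^2)^s$$
locally uniformly in $|\zeta|<1$. The equation $(1-\zeta^2)^s=1$ has the roots $\zeta^2=1-e^{\pm2\pi i/s}$ in this disc. By Hurwitz's theorem, for large $n$ the linearized equation at $v_*$ has additional solutions $e^{zt}$ with $0<|\operatorname{Re}z|<a$.

This does not contradict the classification. It shows that a proof for all $(n,s)$ cannot rest on a two-dimensional kernel at a single weight $\gamma>a$.
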